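\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Ent}{Ent}

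\begin{document}

\title[Focusing Gibbs measures and blowup]
{Focusing log-correlated Gibbs measures are normalizable on solutions that do not blow up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L71, 35B44, 60H30, 81T08}
\keywords{Gibbs measure; log-correlated Gaussian field; blowup; relative entropy}

\begin{abstract}
We consider Gibbs measures on the $d$-dimensional torus with a log-correlated base Gaussian field and a focusing interaction of even degree. These measures, which include the focusing $\Phi^4_2$-measure, are not normalizable. We prove that, for the associated Wick-ordered wave equation, the divergence is entirely due to blowup. For every $T>0$ and every coupling constant $\ld$, the Gibbs measure, with no cutoff and no taming, gives finite positive mass $Z(T)$ to the data whose solutions exist up to time $T$. Consequently, almost every solution either is global and recurrent or blows up in both time directions. For the quartic interaction, we determine the exact rate at which $Z(T)$ diverges as $T\to0$, and we find a transition at $T=\pi$ in the weak coupling limit. Below $\pi$, the mass is exponentially large in $1/\ld$. Above $\pi$, the normalized measure has the perturbation series of the focusing $\Phi^4$-theory and is invariant up to exponentially small errors. The proof runs Levine's concavity argument on probability measures, with relative entropy in place of the infinite energy.
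\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Focusing log-correlated Gibbs measures}

Let $d\ge1$ and give $\T^d=(\R/2\pi\Z)^d$ its normalized Lebesgue measure. Set $D=(1-\Delta)^{d/4}$ and $\omega_n=\jb n^{d/2}$. We denote by $\vec\mu$ the law of
\begin{equation}\label{data}
\vec Y=(Y,Y')=\Big(\sum_{n\in\Z^d}\frac{g_n}{\omega_n}e^{in\cdot x},\ \sum_{n\in\Z^d}g_n'e^{in\cdot x}\Big),
\end{equation}
where $g_n,g_n'$ are standard complex Gaussians, independent apart from the relations $g_{-n}=\overline{g_n}$ and $g'_{-n}=\overline{g'_n}$. Thus $Y$ is the log-correlated Gaussian field, which is the massive free field when $d=2$, and $Y'$ is a white noise.

Let $\pi_N$ be the projection onto the frequencies $|n|\le N$, and let $\sigma_N=\sum_{|n|\le N}\jb n^{-d}$. With $H_\ell(\,\cdot\,;\sigma)$ the Hermite polynomial of degree $\ell$ and variance $\sigma$, the Wick powers are $\wick{u^\ell}=\lim_N H_\ell(\pi_Nu;\sigma_N)$. Throughout, $k\ge4$ is even and $\ld>0$. Our object of study is the $\sigma$-finite focusing Gibbs measure
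\begin{equation}\label{nu}
d\nu=e^{\ld V(u)}\,d\vec\mu,\qquad V(u)=\frac1k\int_{\T^d}\wick{u^k}\,dx .
\end{equation}
We write $V_N$ for the same expression with $H_k(\pi_Nu;\sigma_N)$ in place of $\wick{u^k}$.

The measure $\nu$ has infinite mass. For base fields that are functions, Lebowitz, Rose, and Speer \cite{LRS} dealt with this difficulty by an $L^2$-cutoff; see also \cite{Bo94,OSoT,FOOT}. Brydges and Slade \cite{BS} showed that this fails for the focusing $\Phi^4_2$-measure. Oh, Seong, and Tolomeo \cite[Theorem 1.4]{OST} proved that it fails for $k=4$ in every dimension. Specifically, for any $K>0$, the partition function of
\begin{equation}\label{trunc}
d\rho_{K,N}=Z_{K,N}^{-1}\,\ind_{\{|\int(\pi_Nu)^2dx-\sigma_N|\le K\}}\,e^{\ld V_N(u)}d\vec\mu
\end{equation}
satisfies
\begin{equation}\label{OSTrate}
\log Z_{K,N}\sim N^d(\log N)^2,
\end{equation}
with a sharp constant that depends on the regularization. They also showed that no taming by a power of the Wick-ordered $L^2$-norm helps. Letting the coupling constant vanish with $N$ leads either to divergence or to a Gaussian measure with a cutoff \cite{GOTT}.

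These results do not say what the divergence means for the dynamics. Since \cite{LRS}, non-normalizability has been associated with finite time blowup, mainly because the two phenomena have the same thresholds in the basic examples; see the discussions in \cite{OSoT,OOT}. This suggests a precise question. \emph{Is the Gibbs measure finite once the solutions that blow up are discarded?} We answer it affirmatively for the wave dynamics.

\subsection{The associated wave dynamics}

The measure $\nu$ is the Gibbs measure of the equation
\begin{equation}\label{NLW}
\partial_t^2u+(1-\Delta)^{\frac d2}u=\ld\,\wick{u^{k-1}} ,
\end{equation}
which is one of the models listed in \cite[Subsection 1.2]{OST}. It is the focusing Klein--Gordon equation when $d=2$ and the focusing beam equation when $d=4$.

For $\vec u=(u_0,u_1)$, let $S(t)\vec u=\cos(tD)u_0+D^{-1}\sin(tD)u_1$. We fix
\[
\eps=\frac1{8k},\qquad s=\frac d2-3\eps .
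\]
A solution on an interval $I\ni0$ is a distribution $u\in S(\cdot)\vec u+C(I;H^s)$ satisfying the Duhamel form of \eqref{NLW}. When $d=2$, almost sure local well-posedness is due to Oh and Thomann \cite{OTh}. We need the following version, whose proof uses standard tools and is given in Appendix \ref{SEC:A}.

\begin{proposition}\label{PROP:flow}
There is a Borel set $\X$ with $\vec\mu(\X)=1$ for which the following hold.

\smallskip\noindent
\textup{(i)} Each $\vec u\in\X$ generates a unique maximal solution $u$ on an open interval $(T_-,T_+)\ni0$. If $T_\pm$ is finite, then $\|u(t)-S(t)\vec u\|_{H^s}$ is unbounded as $t\to T_\pm$. The maps $\Phi_t\vec u=(u(t),\partial_tu(t))$ form a Borel local flow on $\X$.

\smallskip\noindent
\textup{(ii)} We have $\nu(\Phi_tA)=\nu(A)$ for every Borel set $A$ on which $\Phi_t$ is defined.
\end{proposition}

\subsection{Normalizability on surviving solutions}

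For $T>0$, define
\[
\Sigma_T=\{\vec u\in\X:T_+(\vec u)>T\},\qquad Z(T)=\nu(\Sigma_T).
\]
Membership in $\Sigma_T$ imposes no bound on any norm of the solution. The following is our main result.

\begin{theorem}\label{THM:1}
Let $d\ge1$, let $k\ge4$ be even, and let $\ld>0$. Then
\[
0<Z(T)<\infty\qquad\text{for every }T>0 .
\]
More precisely, given $\Lambda>0$, there is $C=C(d,k,\Lambda)$ such that
\begin{equation}\label{bound}
\log Z(T)\le C\Big(1+\ld^{-\frac2{k-2}}\,T^{-\frac{2k}{k-2}}\Big)
\end{equation}
for all $0<\ld\le\Lambda$ and $T>0$. The function $Z$ is convex and non-increasing, and $Z(T)\to\infty$ as $T\to0$.
\end{theorem}

Hence $\rho_T=Z(T)^{-1}\nu|_{\Sigma_T}$ is a probability measure for every coupling constant. It involves no frequency cutoff, no taming, and no change of the equation. Theorem \ref{THM:1} also has consequences for the dynamics with Gaussian data.

\begin{corollary}\label{COR:1}
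Under the assumptions of Theorem \ref{THM:1}, the following hold.

\smallskip\noindent
\textup{(i)} For every $T>0$, we have $\nu(T_+\le T)=\infty$. In particular, blowup by time $T$ has positive $\vec\mu$-probability.

\smallskip\noindent
\textup{(ii)} Almost surely, $T_+=\infty$ if and only if $T_-=-\infty$.

\smallskip\noindent
\textup{(iii)} The set $\Sigma$ of data with global solutions has finite Gibbs mass. Thus, unless almost every solution blows up, $\nu(\Sigma)^{-1}\nu|_\Sigma$ is an invariant probability measure for \eqref{NLW}. Almost every global solution is recurrent in $H^{-1}\times H^{-1-\frac d2}$.

\smallskip\noindent
\textup{(iv)} Let $k=4$. For any $K,T>0$, we have $\rho_{K,N}(T_+\le T)\to1$ as $N\to\infty$.
\end{corollary}

Part (iv) locates the mass responsible for \eqref{OSTrate}: it lies on solutions that blow up almost immediately.

Earlier results on blowup with random data, such as \cite{Br,FM}, perturb a known blowup solution. Theorem \ref{THM:1} is of a different nature, since it must account for all data of large Gibbs weight. For finite energy solutions, the natural tool is Levine's concavity argument \cite{Le}, which shows that negative energy forces blowup. In our setting it has no meaning as it stands, because both the energy and the $L^2$-norm are almost surely infinite.

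We therefore apply the argument to measures. Let $A\subset\Sigma_T$, and let $\varrho_t$ be the normalized restriction of $\nu$ to $\Phi_tA$. By invariance, the free energy
\[
\Ent(\varrho_t\,|\,\vec\mu)-\ld\int V\,d\varrho_t=-\log\nu(A)
\]
is conserved. A set of large Gibbs mass thus plays the role of a solution of very negative energy. In place of the $L^2$-norm, we use a convex functional obtained by soft thresholding of Littlewood--Paley pieces, a device borrowed from statistics \cite{DJ}. It removes the Gaussian background and retains the large part of the field. Talagrand's inequality \cite{Tal} then allows us to bound its second time derivative in terms of the entropy, with almost sharp constants. The treatment of the Wick powers of a shifted field follows Barashkov and Gubinelli \cite{BG}.

\subsection{The quartic interaction}

When $k=4$, our argument gives exact asymptotics. For $a\ge\sqrt2$, let $\TT(a)$ be the length of the maximal interval of existence for
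\begin{equation}\label{ODE}
\ddot{\mathsf U}+\mathsf U=\mathsf U^3,\qquad \mathsf U(0)=a,\quad\dot{\mathsf U}(0)=0 .
\end{equation}
The energy of this solution is $-e(a)$, where $e(a)=\frac14a^4-\frac12a^2$. The function $\TT$ decreases from $\TT(\sqrt2)=\pi$ to $0$. For $0<T<\pi$, we set $\EE(T)=e(\TT^{-1}(T))>0$.

\begin{theorem}\label{THM:2}
Let $d\ge1$ and $k=4$.

\smallskip\noindent
\textup{(i)} For fixed $\ld>0$, as $T\to0$,
\[
\log Z(T)=\frac{\Gamma(\frac14)^8}{64\pi^2}\,\frac1{\ld T^4}\,(1+o(1)).
\]

\smallskip\noindent
\textup{(ii)} For fixed $T<\pi$, we have $\ld\log Z(T)\to\EE(T)$ as $\ld\to0$.

\smallskip\noindent
\textup{(iii)} Fix $T>\pi$. For all small $\ld$, all $n\ge0$, and all Borel functions $F$ with $|F|\le1$,
\begin{equation}\label{pert}
\bigg|\int_{\Sigma_T}F\,d\nu-\sum_{m=0}^n\frac{\ld^m}{m!}\int FV^md\vec\mu\bigg|\le C_{n,T}\,\ld^{n+1}.
\end{equation}
Moreover, there are $c,C>0$, depending on $d$ and $T$, such that for all $t\ge0$,
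\begin{equation}\label{meta}
Z(T)-Z(T+t)\le C(1+t)e^{-c/\ld}.
\end{equation}
\end{theorem}

\begin{remark}
The rate in Part (i), unlike that in \eqref{OSTrate}, refers to no frequency cutoff. By Part (iii), for $T>\pi$ the measure $\rho_T$ has the perturbation series of the formal focusing $\Phi^4$-measure, and it depends on $T$ only through exponentially small terms. For $0\le t\le T$, we have $\Sigma_T\cap\Phi_t\Sigma_T=\Phi_t\Sigma_{T+t}$. The total variation distance between $(\Phi_t)_*\rho_T$ and $\rho_T$ is therefore $1-Z(T+t)/Z(T)$, which is exponentially small by \eqref{meta}.

The idea of describing a metastable state by a restricted ensemble goes back to Penrose and Lebowitz \cite{PL}. Greensite and Halpern \cite{GH} proposed, at a formal level, to give meaning to actions unbounded from below through their Langevin dynamics.
\end{remark}

\begin{remark}
We do not decide which alternative holds in Corollary \ref{COR:1}\,(iii), although we expect $\nu(\Sigma)=0$. Odd degrees are not covered, since we use the positivity of $u^k$. The Schr\"odinger dynamics is not covered either, since Levine's argument is specific to equations of second order in time.
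\end{remark}

\section{Preliminary lemmas}

Let $\Delta_M$, with $M$ dyadic, be the usual Littlewood--Paley projectors. We write $\CC^\sigma=B^\sigma_{\infty,\infty}$ and $\HH^\sigma=H^\sigma\times H^{\sigma-d/2}$. The Fr\'echet spaces $\CC^{0-}$, $H^{d/2-}$, and $\HH^{d/2-}$ are the intersections over all smaller regularities. The Cameron--Martin norm of $\vec\mu$ is given by
\[
\|(\Theta,\Theta')\|_{\HH^{d/2}}^2=\|D\Theta\|_{L^2}^2+\|\Theta'\|_{L^2}^2 .
\]
Constants may always depend on $d$ and $k$.

\subsection{Deterministic estimates}

\begin{lemma}\label{LEM:prod}
\textup{(i)} For $0<\dl\le\eps$ and $0\le m\le k$, we have
\[
\|fv_1\cdots v_m\|_{H^{-\dl}}\le C_\dl\|f\|_{\CC^{-\dl/2}}\prod_{i=1}^m\|v_i\|_{H^s}.
\]
\textup{(ii)} Multiplication is continuous from $\CC^{0-}\times H^{d/2-}$ to $\CC^{0-}$.
\end{lemma}

\begin{proof}
The paraproduct estimates \cite[Theorems 2.82 and 2.85]{BCD} give
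\[
\|fg\|_{B^{-a}_{p,\infty}}\les\|f\|_{\CC^{-a}}\|g\|_{B^b_{p,\infty}}\qquad\text{for }0<a<b.
\]
For (i), take $(p,a,b)=(2,\frac\dl2,\eps)$. H\"older's inequality applied to differences gives $\|v_1\cdots v_m\|_{B^\eps_{2,\infty}}\les\prod_i\|v_i\|_{B^\eps_{2k,\infty}}$, and $H^s\subset B^\eps_{2k,\infty}$ because $4\eps\le\frac d{2k}$. For (ii), take $p$ large and $b=\frac d{2p}$. Then $H^{d/2-}\subset B^b_{p,\infty}$ and $B^{-a}_{p,\infty}\subset\CC^{-a-d/p}$.
\end{proof}

\subsection{Tools from stochastic analysis}

The next lemma is a variant of \cite[Proposition 2.3]{OTh} and \cite[Proposition 2.1]{GKO}. In it and in the definition of $\X$, the limit $N\to\infty$ is taken along powers of $2$.

\begin{lemma}\label{LEM:sto}
Given $\dl>0$, there is $\kappa\in(0,1)$ with the following property. Suppose that $0\le\alpha_n=\alpha_{-n}\le\mathsf a\jb n^\kappa$, and let $z$ be the free wave whose data are given by \eqref{data} with $g_n,g_n'$ multiplied by $\sqrt{\alpha_n}$. Then, for $1\le\ell\le k$ and $T>0$,
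\[
X_N=H_\ell\big(\pi_Nz;\E[(\pi_Nz)^2]\big)
\]
converges almost surely in $C([-T,T];\CC^{-\dl})$. For $p\ge2$, the $L^p(\Omega)$-norm of the limit in this space is at most $C_{T,\dl}(\mathsf ap)^{\ell/2}$.
\end{lemma}

\begin{proof}
For $N\le N'$, we have
\[
\E[X_N(t,x)X_{N'}(t',x')]=\ell!\,\Big(\sum_{|n|\le N}\frac{\alpha_n\cos((t-t')\omega_n)}{\jb n^d}e^{in\cdot(x-x')}\Big)^\ell .
\]
If $2k\kappa<d$, the $\ell$-fold convolution of $\jb n^{-d+2\kappa}$ is $O(\jb n^{-d+2\ell\kappa})$. It follows that $\E|\Delta_MX_N(t,x)|^2\les\mathsf a^\ell M^{2\ell\kappa}$ and
\[
\E\big|\Delta_M(X_N(t)-X_{N'}(t'))(x)\big|^2\les\mathsf a^\ell\big(|t-t'|^{2\kappa/d}+N^{-\kappa}\big)M^{2\ell\kappa}.
\]
Choose $\kappa$ so that also $2k\kappa<\dl$. The claims follow from the Wiener chaos estimate \cite[Theorem I.22]{Simon}, the Besov embedding, Kolmogorov's criterion, and the Borel--Cantelli lemma.
\end{proof}

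We define $\X$ as the set of $\vec u\in\HH^{-1}$ such that, with $z=S(\cdot)\vec u$, the sequence $H_\ell(\pi_Nz;\sigma_N)$ converges in $C([-T,T];\CC^{0-})$ for all $T>0$ and $\ell\le k$. This set is Borel and invariant under the linear flow, and $\vec\mu(\X)=1$ by Lemma \ref{LEM:sto}.

Recall that $H_m(x+y;\sigma)=\sum_\ell\binom m\ell H_\ell(x;\sigma)y^{m-\ell}$. Together with Lemma \ref{LEM:prod}\,(ii), this shows that $\X+\HH^{d/2-}=\X$ and that
\begin{equation}\label{binom}
\wick{(Y+\Theta)^m}=\sum_{\ell=0}^m\binom m\ell\wick{Y^\ell}\,\Theta^{m-\ell}
\end{equation}
for $\vec Y\in\X$, $\Theta\in H^{d/2-}$, and $m\le k$. In particular, $v=u-z$ solves
\begin{equation}\label{Duh}
v(t)=\ld\int_0^t\frac{\sin((t-t')D)}D\sum_{\ell=0}^{k-1}\binom{k-1}\ell\wick{z^\ell}\,v^{k-1-\ell}(t')\,dt'.
\end{equation}
For $\vec u\in\X$, we set
\[
[\![\vec u]\!]_T=\max_{1\le\ell\le k}\|\wick{z^\ell}\|_{C([-T,T];\CC^{-\eps/2})}^{1/\ell}.
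\]
Lemma \ref{LEM:sto} gives the tail bounds
\begin{equation}\label{tails}
\vec\mu\big([\![\vec u]\!]_T>r\big)\le C_Te^{-c_Tr^2},\qquad\vec\mu(|V|>r)\le Ce^{-cr^{2/k}}.
\end{equation}

\begin{lemma}\label{LEM:small}
\textup{(i)} Given $T>0$, there is $a_0=a_0(T)>0$ with the following property. If $[\![\vec u]\!]_T\le r$ and $\ld r^{k-2}\le a_0$, then $[-T,T]\subset(T_-,T_+)$ and $|V(u(t))|\le Cr^k$ for $|t|\le T$.

\smallskip\noindent
\textup{(ii)} We have $\vec\mu([\![\vec u]\!]_T\le r)>0$ for all $r,T>0$.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{LEM:prod}\,(i), the right-hand side of \eqref{Duh} is a contraction on the ball of radius $r$ in $C([-T,T];H^s)$. The bound on $V$ follows from \eqref{binom} and the same lemma.

(ii) We move variance from low to high frequencies, as is done in support theorems for singular SPDEs \cite{CF}. Given $N\gg1$, choose $N'$ with $\sum_{N<|n|\le N'}\jb n^{-d}\ge\sigma_N$. Set $\alpha_n=1/N$ for $|n|\le N$, $\alpha_n=\alpha$ for $N<|n|\le N'$, and $\alpha_n=1$ otherwise. Here $\alpha\in[1,2]$ is chosen so that $\sum_n(\alpha_n-1)\jb n^{-d}=0$.

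The resulting Gaussian measure is equivalent to $\vec\mu$, and it has the same Wick constants for all cutoffs beyond $N'$. Moreover, $\alpha_n\le2N^{-\kappa}\jb n^\kappa$. By Lemma \ref{LEM:sto}, this measure gives $\{[\![\vec u]\!]_T\le r\}$ positive probability when $N$ is large.
\end{proof}

For a probability measure $\varrho\ll\vec\mu$, let $\Ent(\varrho)=\int\log\frac{d\varrho}{d\vec\mu}\,d\varrho\ge0$. By Jensen's inequality, $\varrho(B)=1$ implies $\Ent(\varrho)\ge-\log\vec\mu(B)$. We will use Talagrand's transport inequality \cite{Tal} in the following form; see also \cite{FU}.

\begin{lemma}\label{LEM:Tal}
If $\Ent(\varrho)<\infty$, then there are random variables $\vec Y$ and $\vec\Theta=(\Theta,\Theta')$ such that $\vec Y$ has law $\vec\mu$, the sum $\vec Y+\vec\Theta$ has law $\varrho$, and
\[
\E\|\vec\Theta\|^2_{\HH^{d/2}}\le2\Ent(\varrho).
\]
\end{lemma}

Lastly, for a constant $c\in\R$, the Cameron--Martin formula reads
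\begin{equation}\label{CM}
\nu(A)=\E\Big[\ind_A\big(\vec Y+(c,0)\big)\exp\big(\ld V(Y+c)-c\,g_0-\tfrac12c^2\big)\Big].
\end{equation}

\section{Normalizability of the focusing Gibbs measure on surviving solutions}

\subsection{Entropy formulation}

We call a Borel set $A\subset\Sigma_T$ \emph{bounded} if
\[
\sup_{\vec u\in A}\ \sup_{0\le t\le T}\Big(\|\Phi_t\vec u\|_{\HH^{-1}}+\sum_{\ell=1}^k\|\wick{u^\ell(t)}\|_{\CC^{-\eps}}\Big)<\infty .
\]
The Wick powers of a solution are continuous in time with values in $\CC^{0-}$; see Appendix \ref{SEC:A}. Hence every Borel subset of $\Sigma_T$ is an increasing union of bounded sets. It therefore suffices to estimate $\nu(A)$ for bounded $A$, with constants that do not depend on $A$.

Let $A$ be bounded with $\nu(A)>0$. Since $V$ is bounded on $A$, we have $\nu(A)<\infty$. In this subsection, $\E$ denotes the average over data with law $\nu(A)^{-1}\nu|_A$. By Proposition \ref{PROP:flow}\,(ii), the law $\varrho_t$ of $\Phi_t\vec u$ has density $\nu(A)^{-1}\ind_{\Phi_tA}e^{\ld V}$ with respect to $\vec\mu$. Setting
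\[
E=\log\nu(A),\qquad h(t)=\Ent(\varrho_t),
\]
we obtain the conservation law
\begin{equation}\label{cons}
\ld\,\E\big[V(u(t))\big]=h(t)+E,\qquad0\le t\le T.
\end{equation}
All of our upper bounds come from the next proposition.

\begin{proposition}\label{PROP:key}
Given $\eta\in(0,1)$ and $\Lambda>0$, there is $C_\eta=C(\eta,\Lambda,d,k)$ with the following property. For $0<\ld\le\Lambda$, $T>0$, and any bounded $A\subset\Sigma_T$ with $\nu(A)>0$, there is $y\in C^{1,1}([0,T])$ with $y\ge1$ such that, almost everywhere,
\begin{align}
y\ddot y&\ge\dot y^2+(k-2)h+kE-\eta(h+|E|)-C_\eta,\label{Ka}\\
y^2+\dot y^2&\le(2+\eta)h+C_\eta,\label{Kb}\\
\tfrac\ld k\,y^k&\le h+E+\eta(h+|E|)+C_\eta.\label{Kc}
\end{align}
\end{proposition}

We first introduce the functional that defines $y$. Let $0<\eta\le\frac14$ and $b=1+\eta$. Fix a real-valued $\phi\in C_c^\infty((-1,1))$ with $\sum_{j\in\Z}\phi^2(\,\cdot-j)=1$. For $j\ge0$, let $P_j$ be the Fourier multiplier with symbol $\phi(\log_b\jb n^d-j)$. Then $\sum_{j\ge0}P_j^2=\mathrm{Id}$, and the symbol of $P_j$ is supported where
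\begin{equation}\label{shell}
b^{j-1}\le\jb n^d\le b^{j+1}.
\end{equation}
The norm of $P_j$ on $L^p$ is at most $C_\eta$, uniformly in $j$ and $p$.

With the thresholds $\tau_j=b^{j/(2k)}$, define
\[
F_j=\operatorname{sgn}(P_ju)\,\big(|P_ju|-\tau_j\big)_+,\qquad\Gamma_j=\{|P_ju|>\tau_j\}.
\]
For $\vec u=(u,u')$, set
\[
Q(u)=\sum_j\int F_j^2\,dx,\qquad\Psi(u)=\sum_jP_jF_j,\qquad\KK(\vec u)=\sum_j\int_{\Gamma_j}(P_ju')^2dx .
\]
Note that $\|P_ju\|_{L^\infty}\le C_\eta b^{j\eps/d}\|u\|_{\CC^{-\eps}}$ and $\frac\eps d<\frac1{2k}$. Thus, on a bounded subset of $\CC^{-\eps}$, only a fixed finite number of terms in these sums are non-zero.

The following lemma does not involve the dynamics. We prove it in Subsection \ref{SUBSEC:aux}.

\begin{lemma}\label{LEM:static}
Let $\vec u$ be an $\X$-valued random variable whose law has finite entropy $h$. Suppose that $\|u\|_{\CC^{-\eps}}$ and $V(u)$ are bounded. Then there is a number $W\in[0,\infty)$ such that
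\begin{align}
\E\KK+\E\jb{D^2u,\Psi}&\le(2+C\eta)h+C_\eta,\label{S1}\\
\E\KK+\E Q&\le(2+C\eta)h+C_\eta,\label{S2}\\
(\E Q)^{1/2}&\le W^{1/k}+C_\eta,\label{S3}\\
|k\,\E V-W|+\big|\E\jb{\wick{u^{k-1}},\Psi}-W\big|&\le C\eta(W+h)+C_\eta.\label{S4}
\end{align}
Here $C$ depends only on $d,k$, and $C_\eta$ only on $d,k,\eta$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PROP:key}]
It suffices to prove the claim for small $\eta$, with $C\eta$ in place of $\eta$, where $C=C(d,k,\Lambda)$. Set
\[
y(t)^2=1+\E\big[Q(u(t))\big].
\]
For each $j$, the function $P_ju(t,x)$ is $C^2$ in $t$, with bounds that are uniform on $A$. Hence $F_j$ is Lipschitz in $t$, and $\partial_tF_j=\ind_{\Gamma_j}P_j\partial_tu$ almost everywhere. It follows that $y\in C^{1,1}$ and, by \eqref{NLW},
\begin{align}
y\dot y&=\E\sum_j\int_{\Gamma_j}F_j\,P_j\partial_tu\,dx,\label{y1}\\
y\ddot y+\dot y^2&=\E\KK-\E\jb{D^2u,\Psi}+\ld\,\E\jb{\wick{u^{k-1}},\Psi}.\label{y2}
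\end{align}
The Cauchy--Schwarz inequality in \eqref{y1} gives $\dot y^2\le\E\KK$.

Now apply Lemma \ref{LEM:static} at time $t$. Then \eqref{Kb} follows from \eqref{S2}. From \eqref{cons} and \eqref{S4}, we have
\[
|k(h+E)-\ld W|\le C\eta(\ld W+h)+C_\eta .
\]
For small $\eta$, this implies $\ld W\le C(h+|E|)+C_\eta$. Consequently, both $\ld W$ and $\ld\E\jb{\wick{u^{k-1}},\Psi}$ differ from $k(h+E)$ by at most $C\eta(h+|E|)+C_\eta$. Combined with \eqref{S3}, this gives \eqref{Kc}. Combined with \eqref{y2} and \eqref{S1}, it gives
\[
y\ddot y+\dot y^2\ge2\,\E\KK-2h+k(h+E)-C\eta(h+|E|)-C_\eta .
\]
Since $\E\KK\ge\dot y^2$, we obtain \eqref{Ka}.
\end{proof}

\subsection{Proofs of Theorem \ref{THM:1} and Corollary \ref{COR:1}}

\begin{proof}[Proof of Theorem \ref{THM:1}]
\noindent$\bullet$ {\bf Part 1:} We first prove \eqref{bound}. Let $A\subset\Sigma_T$ be bounded, and apply Proposition \ref{PROP:key} with $\eta=\frac12$. If $E$ exceeds a constant depending only on $d,k,\Lambda$, then \eqref{Ka} and \eqref{Kc} give
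\[
y\ddot y-\dot y^2\ge h+E\ge c\,(\ld y^k+E).
\]
Write $y=(E/\ld)^{1/k}e^{f}$ and $m=c\,\ld^{2/k}E^{1-2/k}$. Then
\[
\ddot f\ge m\big(e^{(k-2)f}+e^{-2f}\big)\ge m(1+f^2)\qquad\text{on }[0,T].
\]
Fix a non-zero $\chi_0\in C_c^\infty((0,1))$ and set $\chi(t)=\chi_0(t/T)$. Since $|(\chi^4)''|\le CT^{-2}\chi^2$, integration by parts yields
\[
m\int\chi^4(1+f^2)\,dt\le\frac C{T^2}\int\chi^2|f|\,dt\le m\int\chi^4f^2dt+\frac C{mT^3}.
\]
Thus $m\le CT^{-2}$, that is, $E\le C\ld^{-\frac2{k-2}}T^{-\frac{2k}{k-2}}$. Exhausting $\Sigma_T$ by bounded sets proves \eqref{bound}.

\smallskip
\noindent$\bullet$ {\bf Part 2:} Lemma \ref{LEM:small} shows that $Z(T)>0$. By \eqref{CM} and Jensen's inequality, $\log\nu(\X)\ge\frac\ld kc^k-\frac12c^2$ for every $c\in\R$. Hence $\nu(\X)=\infty$, and $Z(T)\to\infty$ as $T\to0$ by monotone convergence.

For $t,t'>0$, the map $\Phi_{t'}$ sends $\Sigma_{T+t'}\setminus\Sigma_{T+t'+t}$ into $\Sigma_T\setminus\Sigma_{T+t}$. Therefore $Z(T)-Z(T+t)$ is non-increasing in $T$. As $Z$ is monotone, it is convex.
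\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:1}]
Part (i) holds because $\nu(\X)=\infty$ and $Z(T)<\infty$.

The set $\Sigma_\infty=\{T_+=\infty\}$ has finite mass. Its subset $\Phi_t\Sigma_\infty=\Sigma_\infty\cap\{T_-<-t\}$ has the same mass for every $t>0$. Hence $T_-=-\infty$ almost everywhere on $\Sigma_\infty$, and time reversal completes the proof of (ii). Part (iii) follows from Proposition \ref{PROP:flow}\,(ii) and the Poincar\'e recurrence theorem.

For (iv), write $u_N=\pi_Nu$. Under $\rho_{K,N}$, the field $u-u_N$ keeps its Gaussian law and is independent of $u_N$. Moreover, $\|u_N\|_{L^2}^2\les\sigma_N$, and hence $\|u_N\|_{L^\infty}^2\les N^d\sigma_N$. Expanding $V-V_N$ in Wick powers of $u-u_N$, we find
\[
\E_{\rho_{K,N}}\big[(V-V_N)^2\,\big|\,u_N\big]\les N^{-d}\|H_3(u_N;\sigma_N)\|_{L^2}^2+\sum_{\ell=0}^2\|H_\ell(u_N;\sigma_N)\|_{L^2}^2\les N^d\sigma_N^3 .
\]
Splitting according to whether $|V-V_N|>N^{3d/4}$, we obtain
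\[
\rho_{K,N}(\Sigma_T)\le CN^{-d/2}\sigma_N^3+Z_{K,N}^{-1}\,e^{\ld N^{3d/4}}Z(T).
\]
This tends to $0$ by \eqref{OSTrate} and Theorem \ref{THM:1}.
\end{proof}

\subsection{Proof of the auxiliary lemma}\label{SUBSEC:aux}

\begin{proof}[Proof of Lemma \ref{LEM:static}]
The statement depends only on the law of $\vec u$. By Lemma \ref{LEM:Tal}, we may assume that $\vec u=\vec Y+\vec\Theta$. In this proof, $\|\cdot\|_p$ is the norm of $L^p(\Omega\times\T^d)$, so that
\begin{equation}\label{T2}
\|D\Theta\|_2^2+\|\Theta'\|_2^2\le2h .
\end{equation}
We take $W=\|\Theta\|_k^k$. Its finiteness is checked in Step 3.

\smallskip
\noindent$\bullet$ {\bf Step 1: Pointwise bounds.} Set
\[
\theta_j=|P_j\Theta|,\qquad G_j=|P_jY|+b^{-j}|D^2P_jY|+b^{-j/2}|P_jY'|,\qquad B_j=G_j\ind_{\{G_j>\eta\tau_j\}}.
\]
By \eqref{shell}, each term of $G_j(x)$ is the modulus of a Gaussian whose variance is bounded uniformly in $j$. Since $\tau_j$ grows geometrically,
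\begin{equation}\label{bad}
\|B_j\|_k\le C_\eta b^{-j}.
\end{equation}
We have $G_j\le\eta\tau_j+B_j$ everywhere. On $\Gamma_j$, we also have $\tau_j<\theta_j+G_j$, and hence $\tau_j\le2(\theta_j+B_j)$. Therefore
\begin{equation}\label{point}
|F_j|\le(\theta_j+B_j)\ind_{\Gamma_j},\qquad G_j\ind_{\Gamma_j}\le2\eta\theta_j+2B_j .
\end{equation}
From \eqref{shell}, we further obtain
\begin{equation}\label{sq}
\sum_jb^j\|\theta_j\|_2^2\le b\|D\Theta\|_2^2,\qquad\|D^2P_j\Theta\|_2\le b^{j+1}\|\theta_j\|_2 .
\end{equation}

\smallskip
\noindent$\bullet$ {\bf Step 2: The quadratic terms.} We have $\jb{D^2u,\Psi}=\sum_j\int(D^2P_ju)F_j\,dx$ and $|D^2P_ju|\le|D^2P_j\Theta|+b^jG_j$. Thus \eqref{bad}, \eqref{point}, and \eqref{sq} give
\begin{align*}
\E\jb{D^2u,\Psi}&\le\sum_jb^j\big((b+2\eta)\|\theta_j\|_2+2\|B_j\|_2\big)\big(\|\theta_j\|_2+\|B_j\|_2\big)\\
&\le(1+C\eta)\|D\Theta\|_2^2+C_\eta .
\end{align*}
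Similarly, $|P_ju'|\le|P_j\Theta'|+b^{j/2}G_j$. Minkowski's inequality then gives
\[
(\E\KK)^{1/2}\le\|\Theta'\|_2+C\eta\|D\Theta\|_2+C_\eta,\qquad(\E Q)^{1/2}\le\|\Theta\|_2+C_\eta .
\]
Since $\|\Theta\|_2\le\min(\|D\Theta\|_2,\|\Theta\|_k)$, these bounds and \eqref{T2} prove \eqref{S1}, \eqref{S2}, and \eqref{S3}.

\smallskip
\noindent$\bullet$ {\bf Step 3: The potential energy.} Assume for the moment that $W<\infty$, and let $\MM=1+W+2h$. Put $q=k-\frac12$, define $\gamma\in(0,1)$ by $\frac1q=\frac{1-\gamma}k+\frac\gamma2$, and let $\dl=\min(\frac\gamma2,\frac1{4k})$. We use the norms
\[
[f]_p=\|f\|_p+\sup_{0<|x'|\le1}\frac{\|f(\,\cdot+x')-f\|_p}{|x'|^\dl}\sim\sup_MM^\dl\|\Delta_Mf\|_p .
\]
The first expression shows that they satisfy H\"older's inequality. Interpolating between $\|\Delta_M\Theta\|_k\les\MM^{1/k}$ and $\|\Delta_M\Theta\|_2\les M^{-d/2}\MM^{1/2}$, we get
\begin{equation}\label{Th}
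[\Theta]_q\les\MM^{1/q}.
\end{equation}
By Lemma \ref{LEM:sto}, we have $\|\Delta_M\wick{Y^\ell}\|_p\le C_pM^{\dl/2}$ for every $p<\infty$. Hence, for $1\le m\le k-1$ and $\ell\le k$, summation over dyadic blocks gives
\begin{equation}\label{cross}
\big|\E\jb{\wick{Y^\ell},f_1\cdots f_m}\big|\les[f_1\cdots f_m]_{q/m}\les\prod_{i=1}^m[f_i]_q .
\end{equation}
Here we used $q/m>1$. From \eqref{binom}, \eqref{Th}, and \eqref{cross}, we conclude that
\begin{equation}\label{Vest}
|k\,\E V-W|\les\MM^{(k-1)/q}.
\end{equation}
The exponent $(k-1)/q$ is less than $1$, so this gives the first half of \eqref{S4}.

To see that $W<\infty$, insert the indicator of the event $\{\|D\Theta\|_{L^2_x}\le n\}$ in every expectation above. The corresponding quantity $W_n$ is finite by Sobolev's inequality. Since $V(u)$ is bounded, the analogue of \eqref{Vest} bounds $W_n$ uniformly in $n$.

\smallskip
\noindent$\bullet$ {\bf Step 4: The nonlinearity.} Write
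\[
r=\Psi-\Theta=\sum_jP_jr_j,\qquad r_j=F_j-P_j\Theta .
\]
On the one hand, $|F_j-P_ju|\le\tau_j$ implies $|r_j|\le2\tau_j+B_j$. On the other hand, \eqref{point} implies $|r_j|\le2\theta_j+B_j$. Hence, by \eqref{bad} and \eqref{sq},
\[
\|r_j\|_k\le2\min\Big(\tau_j,\ \tau_j^{1-\frac2k}\|\theta_j\|_2^{\frac2k}\Big)+\|B_j\|_k\le C_\eta\min\Big(\tau_j,\ b^{-\frac j{2k}}\MM^{\frac1k}\Big).
\]
We use the first bound for $j\le J$ and the second for $j>J$, where $J=J(\eta,d,k)$ is large. Since $\frac\dl d<\frac1{2k}$, we obtain
\begin{equation}\label{rest}
[r]_k\le C_\eta\sum_jb^{j\dl/d}\|r_j\|_k\le\eta\MM^{1/k}+C_\eta .
\end{equation}
In particular, $[\Psi]_q\le C_\eta\MM^{1/q}$. By \eqref{binom},
\[
\E\jb{\wick{u^{k-1}},\Psi}-W=\E\jb{\Theta^{k-1},r}+\sum_{\ell=1}^{k-1}\binom{k-1}\ell\E\jb{\wick{Y^\ell},\Theta^{k-1-\ell}\Psi}.
\]
By \eqref{rest}, the first term has modulus at most $\MM^{1-1/k}\|r\|_k\le2\eta\MM+C_\eta$. By \eqref{cross}, the sum has modulus at most $C_\eta\MM^{(k-1)/q}\le\eta\MM+C_\eta$. This completes the proof of \eqref{S4}.
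\end{proof}

\section{Exact asymptotics for the quartic interaction}

In this section, $k=4$ and $\ld\le\Lambda$. If $\mathsf U$ solves \eqref{ODE}, then $\xi=\mathsf U/a$ satisfies $\dot\xi^2=q_a(\xi)$, where
\[
q_a(\xi)=(\xi^2-1)\big(\tfrac12a^2(\xi^2+1)-1\big).
\]
For $a\ge\sqrt2$ and $\xi\ge1$, we have
\begin{equation}\label{qa}
\tfrac12a^2\xi^2(\xi^2-1)\le q_a(\xi)\le a^2\xi^2(\xi^2-1).
\end{equation}
The function $\TT(a)=2\int_1^\infty q_a^{-1/2}d\xi$ is continuous and strictly decreasing, with $\TT(\sqrt2)=\pi$ and $\pi\le a\TT(a)\le\sqrt2\pi$. As $a\to\infty$, we have $a\TT(a)\to\sqrt2\varpi$, where
\[
\varpi=2\int_1^\infty\frac{d\xi}{\sqrt{\xi^4-1}}=\frac{\Gamma(\frac14)^2}{2\sqrt{2\pi}} .
\]
Hence $\EE$ is continuous, and $T^4\EE(T)\to\varpi^4=\Gamma(\frac14)^8/(64\pi^2)$ as $T\to0$.

Parts (i) and (ii) of Theorem \ref{THM:2} will therefore follow from the bounds
\begin{equation}\label{two}
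(1-o(1))\,\EE\big((1+\gamma)T\big)\le\ld\log Z(T)\le\EE\Big(\frac T{1+\gamma}\Big)+C_\gamma\ld
\end{equation}
for each small $\gamma>0$. Here $o(1)$ refers to either of the two limits in the theorem.

\subsection{The upper bound}

Let $A\subset\Sigma_T$ be bounded, let $\beta=2\eta$ be small, and suppose that $E\ge C_\eta/\eta$. With $X=2h+4E$, Proposition \ref{PROP:key} gives
\[
y\ddot y\ge\dot y^2+(1-\eta)X,\qquad\max\Big(y^2+\dot y^2+4E,\ \tfrac\ld2y^4+2E\Big)\le(1+\eta)X.
\]
In particular, $y$ is strictly convex. Let $t_0$ be its minimum point. Set $a_*=\sqrt\ld\,y(t_0)$ and $\xi=y/y(t_0)\ge1$, and define $a>\sqrt2$ by $e(a)=\ld E$. Then
\begin{equation}\label{xi}
\xi\ddot\xi\ge\dot\xi^2+(1-\beta)\max\Big(\xi^2+\dot\xi^2+\frac{4e(a)}{a_*^2},\ \frac{a_*^2}2\xi^4+\frac{2e(a)}{a_*^2}\Big).
\end{equation}
We claim that
\begin{equation}\label{xi2}
\xi\ddot\xi\ge m\,\dot\xi^2+(1-\beta)g(\xi),
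\end{equation}
where
\[
(m,g)=\begin{cases}\big(2-\beta,\ \xi^2+a^2-2\big),&\text{if }a_*\le a,\\[2pt]\big(1,\ \tfrac12a^2\xi^4+\tfrac12a^2-1\big),&\text{if }a_*>a.\end{cases}
\]
In the first case, use the first entry of the maximum in \eqref{xi}. In the second case, use the second entry, which is increasing in $a_*\ge a$ because $4e(a)\le a^4$.

A direct computation shows that $\frac\xi2q_a'=a^2\xi^4-\xi^2$. This equals $2q_a+g$ in the first case and $q_a+g$ in the second. In both cases, the function $p=(1-\beta)\xi^{-2\beta}q_a$ thus satisfies
\[
\tfrac\xi2p'\le mp+(1-\beta)g,\qquad p(1)=0 .
\]
On $[t_0,T]$ we have $\dot\xi\ge0$, so \eqref{xi2} implies
\[
\frac d{dt}\Big[\xi^{-2m}\big(\dot\xi^2-p(\xi)\big)\Big]\ge0 .
\]
Hence $\dot\xi^2\ge p(\xi)$ on this interval. Arguing in the same way on $[0,t_0]$, we obtain
\[
T\le\frac2{\sqrt{1-\beta}}\int_1^\infty\frac{\xi^\beta}{\sqrt{q_a(\xi)}}\,d\xi .
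\]
By \eqref{qa}, the right-hand side is at most $(1+\gamma)\TT(a)$ when $\beta$ is small, uniformly in $a$. Therefore $\ld E=e(a)\le\EE(T/(1+\gamma))$. This proves the upper bound in \eqref{two}.

\subsection{The lower bound}

Assume that $(1+\gamma)T<\pi$, and define $a$ by $\TT(a)=(1+\gamma)T$. Let $U=\ld^{-1/2}\mathsf U$ and $I=[-\frac T2,\frac T2]$. In this subsection, constants may depend on $\gamma$ and $\Lambda$.

At a time $t\in I$, the solution $\mathsf U$ blows up within time $\frac12\TT(\mathsf U(t))\les1/\mathsf U(t)$ in the direction in which it increases. This time is at least $\frac\gamma2T$, and so
\begin{equation}\label{U}
\sqrt\ld\,U(t)\le C/T\qquad\text{on }I .
\end{equation}
We show that, with probability tending to $1$, the solution with data $\vec Y+(U(0),0)$ exists on $I$.

Consider the linearized equation
\[
\partial_t^2\zeta+D^2\zeta=3\ld U^2\zeta .
\]
By \eqref{U} and Gronwall's inequality, each Fourier mode $\varphi$ of a solution and the free mode $\varphi_0$ with the same data satisfy
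\[
\sup_I|\varphi-\varphi_0|\le C\min\big(1,(T\omega_n)^{-1}\big)\sup_I|\varphi_0| .
\]
This has two consequences. First, the Green's function $\mathcal G(t,t')$ of the linearized equation is a Fourier multiplier bounded by $C\min(T,\omega_n^{-1})$. Thus
\begin{equation}\label{Green}
\|\mathcal G(t,t')\|_{H^{-\eps}\to H^s}\le CT^{4\eps/d}.
\end{equation}
Second, let $\zeta$ be the solution with data $\vec Y$. Then $\zeta-S(\cdot)\vec Y\in C(I;H^{d/2-})$. For fixed $t$, the field $\zeta(t)$ has the law considered in Lemma \ref{LEM:sto}, with weights satisfying
\[
|\alpha_n-1|\le C\min\big(1,(T\omega_n)^{-1}\big).
\]
Its Wick constants differ from $\sigma_N$ by $O(\log(2+T^{-1}))$. Hence the random variable
\[
\mathcal Y=1+\frac1T\int_I\sum_{\ell=1}^3\|\wick{\zeta^\ell(t)}\|_{\CC^{-\eps/2}}\,dt
\]
satisfies $\E\mathcal Y\le C\log(2+T^{-1})$.

Writing $u=U+\zeta+w$, we must solve
\[
w(t)=\ld\int_0^t\mathcal G(t,t')\Big(3U\,\wick{(\zeta+w)^2}+\wick{(\zeta+w)^3}\Big)(t')\,dt'.
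\]
We use \eqref{U}, \eqref{Green}, and Lemma \ref{LEM:prod}\,(i). On the unit ball of $C(I;H^s)$, both the size and the Lipschitz constant of the right-hand side are at most $C\sqrt\ld\,T^{4\eps/d}\mathcal Y$. This tends to $0$ in probability in both limits, which proves the claim.

By Proposition \ref{PROP:flow}\,(ii), we have $Z(T)=\nu\big(I\subset(T_-,T_+)\big)$. Apply \eqref{CM} with $c=U(0)=a/\sqrt\ld$. In both limits, $c\to\infty$ and $a$ stays away from $\sqrt2$, so that $e(a)/\ld\sim\ld c^4$. By \eqref{binom} and $\ld c^2\ge2$, with probability at least $\frac34$ the exponent in \eqref{CM} is at least
\[
\frac{e(a)}\ld-C\ld c^3=(1-o(1))\frac{e(a)}\ld .
\]
This proves the lower bound in \eqref{two}.

\subsection{The weakly coupled regime}

We now prove Theorem \ref{THM:2}\,(iii). Fix $T>\pi$, and let $B=\{|V|\le b_0\ld^{-2}\}$. On $B$, we have $\ld|V|\le\sqrt{b_0|V|}$. By \eqref{tails}, we can therefore fix $b_0>0$, independent of $T$ and $\ld$, such that
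\begin{equation}\label{Bint}
\int_Be^{2\ld|V|}d\vec\mu\le C .
\end{equation}
Taylor's formula, \eqref{Bint}, and \eqref{tails} give \eqref{pert} with $B$ in place of $\Sigma_T$. It remains to show that
\begin{equation}\label{sym}
\nu(B\setminus\Sigma_T)+\nu(\Sigma_T\setminus B)\le Ce^{-c/\ld}.
\end{equation}
Indeed, \eqref{sym} yields \eqref{pert}. Applied at $T$ and at $T+1$, it also yields $Z(T)-Z(T+1)\le Ce^{-c/\ld}$, and \eqref{meta} follows by convexity.

Let $B'=\{[\![\vec u]\!]_T\le a_1\ld^{-1/2}\}$, where $a_1=a_1(T)$ is small. By Lemma \ref{LEM:small}\,(i), solutions starting in $B'$ exist on $[-T,T]$ and remain in $B$ there. By \eqref{tails}, we have $\vec\mu(\X\setminus B')\le e^{-c_0/\ld}$ for small $\ld$. Since $B'\subset\Sigma_T$, the bound on $\nu(B\setminus\Sigma_T)$ follows from \eqref{Bint} and the Cauchy--Schwarz inequality.

Next, let $A\subset\Sigma_T\setminus B$ be bounded. Then $\Phi_tA\cap B'=\emptyset$ for $0\le t\le T$, and hence
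\[
h(t)\ge c_0/\ld\qquad\text{for all }t\in[0,T].
\]
Choose $\eta$ so small that $\vartheta=\frac{2-3\eta}{2+2\eta}$ satisfies $\vartheta T>\pi$. Suppose that $E\ge-\frac{\eta c_0}{5\ld}$. For small $\ld$, we then have $4E-\eta|E|\ge-\eta h$ and $C_\eta\le\eta h$. Thus \eqref{Ka} and \eqref{Kb} give
\[
y\ddot y\ge\dot y^2+(2-3\eta)h\ge(1+\vartheta)\dot y^2+\vartheta y^2 .
\]
This means that the positive function $f=y^{-\vartheta}$ satisfies $\ddot f\le-\vartheta^2f$ on $[0,T]$. Testing against $\sin(\pi t/T)$ gives $\vartheta T\le\pi$, a contradiction. Hence $\nu(A)\le e^{-\eta c_0/(5\ld)}$. Exhausting $\Sigma_T\setminus B$ by bounded sets proves \eqref{sym}, and completes the proof of Theorem \ref{THM:2}.

\appendix

\section{The local flow and its invariance}\label{SEC:A}

Here we prove Proposition \ref{PROP:flow}.

\smallskip
(i) Let $\vec u\in\X$ and $z=S(\cdot)\vec u$. By Lemma \ref{LEM:prod}\,(i), the nonlinearity in \eqref{Duh} maps $H^s$ to $H^{-\dl}$ for every $0<\dl\le\eps$. It is Lipschitz on bounded sets, locally uniformly in time. The Duhamel operator gains $\frac d2$ derivatives. The contraction principle therefore gives a unique maximal solution $v$, the blowup criterion, and the regularity $(v,\partial_tv)\in C((T_-,T_+);\HH^{d/2-})$.

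It follows that $\Phi_t\vec u\in\X$. By \eqref{binom} and Lemma \ref{LEM:prod}\,(ii), the Wick powers $\wick{u^\ell(t)}$ are continuous in $t$ with values in $\CC^{0-}$. The nonlinearity equals $\lim_NH_{k-1}(\pi_Nu;\sigma_N)$, so it does not depend on the decomposition $u=z+v$. Restarting at an intermediate time thus produces the same solution, which is the local flow property. The lifespan is lower semicontinuous, and the solution is continuous, as a function of the Wick powers of $z$. These are Borel functions of $\vec u$.

\smallskip
(ii) Let $\Phi^N_t$ be the local flow of
\[
\partial_t^2u+D^2u=\ld\,\pi_NH_{k-1}(\pi_Nu;\sigma_N).
\]
It is the product of a finite-dimensional Hamiltonian flow and the linear flow on the high frequencies. By Liouville's theorem, it preserves $e^{\ld V_N}\vec\mu$ where it is defined.

Let $\vec u$ belong to the domain $\mathcal D_t$ of $\Phi_t$. By the definition of $\X$, Lemma \ref{LEM:prod}\,(i), and Gronwall's inequality, $\Phi^N_t\vec u$ is defined for large dyadic $N$, and its nonlinear part converges to $(v,\partial_tv)(t)$ in $\HH^s$. Consequently,
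\[
\Phi_t^N\vec u\to\Phi_t\vec u\ \text{ in }\HH^{-1},\qquad V_N(\Phi^N_t\vec u)\to V(\Phi_t\vec u).
\]
For bounded continuous $F\ge0$ on $\HH^{-1}$, Fatou's lemma gives
\[
\int_{\mathcal D_t}\big(Fe^{-\ld V}\big)\circ\Phi_t\,d\nu\le\liminf_{N\to\infty}\int\big(Fe^{-\ld V_N}\big)\circ\Phi^N_t\;e^{\ld V_N}d\vec\mu\le\int F\,d\vec\mu ,
\]
where the middle integral is taken over the domain of $\Phi^N_t$. Thus $(\Phi_t)_*(\nu|_{\mathcal D_t})\le\nu$ for every $t\in\R$. For a Borel set $A\subset\mathcal D_t$, the set $\Phi_tA=\Phi_{-t}^{-1}(A)$ is Borel. Applying the last inequality at $t$ and at $-t$ gives $\nu(A)\le\nu(\Phi_tA)\le\nu(A)$. \qed

\end{document}
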